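\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\bf\arabic{paraga}.\ }}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\Tw{\mathcal{T}_\omega}
\def\Id{\mathrm{Id}}
\def\dist{\mathrm{dist}}

\title{\LARGE{\textbf{Smooth Diophantine tori are never isolated,\\ but Liouville tori can be}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a Diophantine Lagrangian invariant torus of a $C^\infty$ Hamiltonian is always accumulated by KAM tori, in any dimension and with no non-degeneracy assumption. This was known for real-analytic Hamiltonians (Eliasson, Fayad and Krikorian) and in two degrees of freedom (Herman's last geometric theorem). Conversely, for every Liouville frequency we construct a smooth Hamiltonian whose only compact minimal set is a Lagrangian torus with this frequency. For a residual set of frequencies the Hamiltonian can be taken real-analytic. These results answer questions of Bounemoura, of Eliasson, Fayad and Krikorian, and of Farr\'e and Fayad.
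\end{abstract}

\section{Introduction and main result}

\paraga Fix $n\geq 2$ and write $\T^n=\R^n/\Z^n$. We study the equations $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$ for a Hamiltonian
\begin{equation}\label{Ham}
H(\theta,I)=\omega\cdot I+O(|I|^2),\qquad (\theta,I)\in\T^n\times\R^n,
\end{equation}
defined at least near the invariant Lagrangian torus $\Tw:=\T^n\times\{0\}$. Smooth means $C^\infty$, and $|\,.\,|$ is the Euclidean norm or the associated operator norm. The frequency $\omega$ is always non-resonant, so that the flow on $\Tw$ is minimal. It is \emph{Diophantine} if it belongs to
\[ D(\gamma,\tau):=\{\alpha\in\R^n \;|\; |k\cdot\alpha|\geq\gamma|k|^{-\tau}\ \text{for all } k\in\Z^n\setminus\{0\}\} \]
for some $\gamma,\tau>0$, and \emph{Liouville} otherwise. A \emph{KAM torus} is a smooth invariant Lagrangian graph over $\T^n$ on which the flow is smoothly conjugate to a Diophantine linear flow.

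Must there be other invariant tori close to $\Tw$? Bounemoura proved in \cite{Bou16} that KAM tori have density one at $\Tw$, for any non-resonant $\omega$, as soon as the matrix $\int_{\T^n}\partial_I^2H(\theta,0)d\theta$ is invertible. He then asked whether $\Tw$ is still accumulated by invariant tori when this hypothesis is dropped, for real-analytic and for smooth Hamiltonians (Questions 1 and 3 in \cite{Bou16}). We answer both questions. In the smooth case we determine exactly the frequencies for which the answer is positive.

\begin{theorem}\label{main}
Let $n\geq2$.
\begin{itemize}
\item[(1)] If $\omega$ is Diophantine, then for every smooth $H$ as in~\eqref{Ham}, the torus $\Tw$ is accumulated by KAM tori, even within its own energy level.
\item[(2)] If $\omega$ is Liouville, there is a smooth $H$ as in~\eqref{Ham}, defined on $\T^n\times\R^n$, such that every non-empty compact invariant set contains $\Tw$.
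\item[(3)] For $\omega$ in a dense $G_\delta$ subset of $\R^n$, the Hamiltonian in (2) can be taken real-analytic.
\end{itemize}
\end{theorem}

In (2) and (3) the whole phase space thus contains no periodic orbit and no other quasi-periodic torus, whatever its dimension, regularity or frequency. The precise forms of the three assertions are Theorems~\ref{thmdio}, \ref{thmsmooth} and~\ref{thmana} below. Theorem~\ref{thmdio} is an alternative: either KAM tori fill a set of positive measure in every neighborhood of $\Tw$, or $\Tw$ belongs to a smooth one-parameter family of KAM tori. Theorem~\ref{thmline} shows that for $n\geq 3$ this family may be all there is. Assertion (1) also holds for symplectic maps.

\paraga Assertion (1) was known in two situations. For smooth area-preserving maps it follows from Herman's last geometric theorem \cite{FK09}, whose version for flows with $n=2$ is in \cite{EFK15}. For real-analytic $H$ and any $n$, accumulation by KAM tori is the main theorem of Eliasson, Fayad and Krikorian \cite{EFK15}. Their proof rests on the Birkhoff normal form. When the latter is degenerate, analyticity turns a formal family of tori into a true one, and this step has no smooth counterpart. They proposed to construct a smooth isolated KAM torus, so as to show that their theorem is a purely analytic phenomenon (\cite[\S2.4]{EFK15}). By (1), there is no such torus.

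In the other direction, tori which are not accumulated by a \emph{positive measure} of invariant tori were constructed in the smooth category for $n\geq4$ in \cite{EFK15} and for $n=3$ by Fayad and Saprykina \cite{FS17}. In the analytic category they were constructed by Farr\'e and Fayad \cite{FF22}, for $n\geq 3$ and sufficiently Liouville frequencies. In all these examples at least a hyperplane of actions is foliated by invariant tori. The existence of an isolated Liouville torus is stated in \cite{FF22} as an open problem, even for smooth Hamiltonians. The paper \cite{FF22} also gives Lyapunov unstable analytic tori for $n\geq3$, in answer to Question 2 of \cite{Bou16}. The tori in (3) are unstable as well, for $n=2$ included.

The proof of (1) does not use the Birkhoff normal form. We first construct a smooth function $h$ of $n$ variables such that every point where $\nabla h$ lies in $D(\gamma,\tau)$ gives a KAM torus. For this we use the counter-term method of Moser, R\"ussmann and Herman (see \cite{Fej04}, \cite{EFK15}) and Percival's action functional \cite{Per79}. Related objects are the integrable Hamiltonian of P\"oschel \cite{Pos82} in the non-degenerate case, and the potential of \cite{GHL14} at a fixed frequency. What matters here is that the frequency map is exactly a gradient. A classical result of Hartman and Nirenberg \cite{HN59} says that a gradient map with vanishing Jacobian is constant along straight segments. Our main step, Proposition~\ref{ruling}, is a quantitative form of this fact. It implies that either $\nabla h$ is constant on a segment through the origin, or its image contains balls which are too large to avoid $D(\gamma,\tau)$.

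Assertions (2) and (3) are proved by the conjugation method of Anosov and Katok \cite{AK70}, which Katok brought to Hamiltonian flows in \cite{Kat73}. As in \cite{FS05}, polynomial bounds on the conjugacies give access to every Liouville frequency. As in Berger's work \cite{Ber24}, analytic conjugacies are obtained by composing entire shears. Unlike those of \cite{EFK15} and \cite{FF22}, our construction uses no conserved action as a parameter, and this is why no hyperplane of tori survives.

\paraga We do not address Herman's conjecture \cite{Her98} on the measure of KAM tori in the analytic case. Moreover, the arithmetic condition in (3) is not explicit, so the following question remains.

\begin{question}
For which Liouville vectors $\omega$ can $\Tw$ be isolated when $H$ is real-analytic?
\end{question}

\section{Proof}

\paraga We begin with the Diophantine case. Fix $\gamma,\tau>0$ such that $\omega\in D:=D(\gamma,\tau)$; their values will be chosen in \S2.5. We write $\|\,.\,\|_s$ for the $C^s$ norm on $\T^n$, and $C$ for positive constants which may change from line to line.

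We use the following standard inequalities (see \cite[Appendix A]{Hor76}):
\begin{gather*}
\|f\|_r\leq C\|f\|_0^{1-r/s}\|f\|_s^{r/s}\quad (r\leq s),\qquad
\|f_1f_2\|_s\leq C(\|f_1\|_s\|f_2\|_0+\|f_1\|_0\|f_2\|_s),\\
\|f\circ g^{\pm1}\|_s\leq C(\|f\|_s+\|w\|_s\|f\|_1)\qquad (g=\Id+w,\ \|Dw\|_0\leq1/2),
\end{gather*}
and $\|Q(\cdot,f)\|_s\leq C(1+\|f\|_s)$ for a fixed smooth $Q$ and bounded $\|f\|_0$.

Let $\zeta$ be a smooth even function, equal to $1$ on $[-1/4,1/4]$ and to $0$ outside $(-1/2,1/2)$. The Fourier multiplier $J_N$ with symbol $\zeta(|k|/N)$ takes values in trigonometric polynomials of degree at most $N$, and satisfies
\[ \|J_Nf\|_{s+t}\leq CN^t\|f\|_s,\qquad \|f-J_Nf\|_s\leq CN^{-t}\|f\|_{s+t}. \]
Following \cite{EFK15}, for any $\alpha\in\R^n$ we let $\Pi_\alpha$ and $R_\alpha$ be the multipliers which vanish on constants and have, for $k\neq0$, the symbols
\[ \zeta(\gamma^{-1}|k|^\tau k\cdot\alpha),\qquad \frac{1-\zeta(\gamma^{-1}|k|^\tau k\cdot\alpha)}{2\pi i\,k\cdot\alpha}. \]
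These symbols are smooth in $\alpha$, and each of their derivatives grows polynomially in $k$, uniformly in $\alpha$. We have
\begin{equation}\label{cohom}
\alpha\cdot\nabla R_\alpha f=f-\int_{\T^n} f-\Pi_\alpha f.
\end{equation}
If $\dist(\alpha,D)<\gamma N^{-\tau-1}/2$, then $|k\cdot\alpha|\geq\gamma|k|^{-\tau}/2$ for $0<|k|\leq N$. The symbol of $\Pi_\alpha$ then vanishes for these $k$, so that
\begin{equation}\label{tail}
\|\Pi_\alpha f\|_0\leq C_sN^{n-s}\|f\|_s,\qquad s>n.
\end{equation}

\paraga The next statement is a counter-term theorem of a familiar type. We give a proof because we need smoothness in all parameters on an open set.

\begin{proposition}\label{counter}
Let $H$ be smooth and as in~\eqref{Ham}. There exist $S(\theta,p)\in\R$, $w(\theta,p)\in\R^n$, $\lambda(p)\in\R^n$ and $e(p)\in\R$, smooth in $\theta\in\T^n$ and in $p=(c,\alpha)$ near $(0,\omega)\in\R^n\times\R^n$, with the following properties. The map $g=\Id+w(\cdot,p)$ is a diffeomorphism of $\T^n$. If $c=0$, then $S=0$, $w=0$, $\lambda=\alpha-\omega$ and $e=0$. If $\alpha\in D$, then
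\begin{equation}\label{HJ}
H(\theta,v)+\lambda\cdot v=e,\qquad Dg\,V=\alpha,
\end{equation}
where $v:=c+\nabla S$ and $V:=\partial_IH(\theta,v)+\lambda$.
\end{proposition}

\begin{proof}
Write $H=\omega\cdot I+Q$. As $v$ will vanish for $c=0$, we may cut off $Q$ and assume that it has compact support in $\T^n\times\R^n$. Let $|c|<1$ and $|\alpha-\omega|<1$. We take $x=(S,w,\lambda-\alpha+\omega,e-\alpha\cdot c)$ as the unknown, and define the error $E=(E_1,E_2)$ by
\[ E_1=H(\theta,v)+\lambda\cdot v-e,\qquad E_2=Dg\,V-\alpha. \]
At $x=0$ it equals $(Q(\theta,c),\partial_IQ(\theta,c))$. Its derivative in a direction $\hat x=(\hat S,\hat w,\hat\lambda,\hat e)$ is
\[ DE\,\hat x=\big(V\cdot\nabla\hat S+\hat\lambda\cdot v-\hat e,\ \ D\hat w\,V+Dg(\hat\lambda+\partial_I^2H\,\nabla\hat S)\big). \]

\emph{The Newton step.} Set
\[ Mf=\int_{\T^n}f\circ g^{-1},\qquad Gf=(R_\alpha(f\circ g^{-1}))\circ g,\qquad Pf=(\Pi_\alpha(f\circ g^{-1}))\circ g. \]
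By~\eqref{cohom}, $(Dg^{-1}\alpha)\cdot\nabla Gf=f-Mf-Pf$, where $Dg^{-1}$ is the inverse of the matrix $Dg$. We define $\hat x=\hat x(x,p)$ by
\begin{gather*}
f_1=E_1+\hat\lambda\cdot v,\qquad \hat S=-Gf_1,\qquad \hat e=Mf_1,\\
f_2=E_2+Dg(\hat\lambda+\partial_I^2H\,\nabla\hat S),\qquad \hat w=-Gf_2,
\end{gather*}
where $\hat\lambda$ is determined by the affine equation $Mf_2=0$. Since $G$ vanishes on constants, the linear part of this equation is close to the identity when $x$ is small in a fixed $C^s$ norm. As $V=Dg^{-1}(\alpha+E_2)$, we obtain
\begin{equation}\label{newton}
E+DE\,\hat x=\big(Pf_1+\nabla\hat S\cdot Dg^{-1}E_2,\ \ Pf_2+D\hat w\,Dg^{-1}E_2\big).
\end{equation}
The correction $\hat x$ is linear in $E$, and is obtained by finitely many of the operations estimated in \S2.1. So there are an integer $d\geq1$ and $\kappa>0$ such that, for $\|x\|_d\leq\kappa$, we have $\|Dw\|_0\leq1/2$ and, for all $s$,
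\begin{equation}\label{tame}
\|\hat x\|_0\leq C\|E\|_d,\qquad \|E\|_s+\|\hat x\|_s+\|(f_1,f_2)\circ g^{-1}\|_s\leq C_s(1+\|x\|_{s+d}).
\end{equation}

\emph{The iteration.} Let $N_0$ be large, $N_{j+1}=N_j^{3/2}$, and let $D_j$ be the open neighborhood of $D$ of radius $\gamma N_j^{-\tau-1}/2$. Choose smooth functions $0\leq\chi_j\leq1$, supported in $D_j$ and equal to $1$ on $D_{j+1}$, whose derivatives of order $l$ are $O(N_j^{l(\tau+1)})$. Define
\[ x_0=0,\qquad x_{j+1}=x_j+\chi_j(\alpha)J_{N_j}\hat x_j,\qquad \hat x_j=\hat x(x_j,p). \]
Assume that $\|x_i\|_d<\kappa$ for $i\leq j$. Until $N_0$ is chosen, constants do not depend on $N_0$, $j$ or $p$. For $s\geq d$ and $i<j$, \eqref{tame} gives $1+\|x_{i+1}\|_s\leq C_sN_i^d(1+\|x_i\|_s)$. Since $\prod_{i<j}N_i\leq N_j^2$ and $C_s^j=O(N_j)$, it follows that
\begin{equation}\label{high}
\|x_j\|_s+\|E(x_j)\|_s+\|\hat x_j\|_s\leq C_sN_j^{3d}\qquad\text{for all } s.
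\end{equation}
Suppose that $\|E(x_j)\|_0\leq KN_j^{-a}$, with $a\geq12$. We interpolate with~\eqref{high} for large $s$, first for $E(x_j)$ and then for $\hat x_j$. With constants depending on $a$ and $K$, this gives
\[ \|E(x_j)\|_d\leq CN_j^{1-a},\qquad \|\hat x_j\|_d\leq CN_j^{2-a}. \]
If moreover $\alpha\in D_{j+1}$, then Taylor's formula, together with~\eqref{tail} and \eqref{newton}--\eqref{high}, gives for large $s$
\begin{equation}\label{quad}
\|E(x_{j+1})\|_0\leq C\big(\|E(x_j)\|_0+\|\hat x_j\|_1\big)\|\hat x_j\|_1+C_sN_j^{n-s+3d}\leq CN_j^{4-2a}\leq CN_{j+1}^{-10a/9}.
\end{equation}
Take $a=12$ and $K=1$. Choose $N_0$ large, and then $\rho>0$ such that $\|E(0)\|_0\leq N_0^{-12}$ for $|c|<\rho$. Recall that $x_{j+1}=x_j$ if $\alpha\notin D_j$. By induction, $\|E(x_j)\|_0\leq N_j^{-12}$ for $\alpha\in D_j$, while $\|x_j\|_d\leq C\sum_iN_i^{-10}<\kappa$ for all $\alpha$. The sequence is therefore well defined on $\mathcal P=\{|c|<\rho,\ |\alpha-\omega|<1\}$. Each further use of~\eqref{quad} multiplies the exponent $a$ by $10/9$. Hence, uniformly on $\mathcal P$,
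\begin{equation}\label{fast}
\|x_{j+1}-x_j\|_0=O(N_j^{-a})\qquad\text{for every } a.
\end{equation}

\emph{Smoothness.} Consider the map $(x,p)\mapsto x+\chi_j(\alpha)J_{N_j}\hat x(x,p)$ on the trigonometric polynomials $x$ of degree at most $N_j$ with $\|x\|_d<\kappa$. Differentiating the formulas for $\hat x$ a fixed number of times in $(x,p)$ involves only a fixed number of derivatives in $\theta$, and by Bernstein's inequality each of them costs a factor $CN_j$. So the derivatives of order at most $l$ of this map are bounded, for the norm $\|\,.\,\|_0$, by $N_j^{C_l}$. Let $m_{j,l}$ be one plus the supremum of the derivatives of $x_j$ in $p$ of order at most $l$. The chain rule gives
\[ m_{j+1,l}\leq N_j^{C_l}\big(m_{j,l}+m_{j,l-1}^l\big). \]
Using $\prod_{i<j}N_i\leq N_j^2$ and induction on $l$, we find that $m_{j,l}$ is bounded by a power of $N_j$ depending only on $l$. By Bernstein's inequality, so is the $C^l$ norm of $x_{j+1}-x_j$ on $\T^n\times\mathcal P$. Interpolation with~\eqref{fast} now shows that $x_j$ converges in $C^l(\T^n\times\mathcal P)$ for every $l$. The limit solves $E=0$ when $\alpha\in D$. When $c=0$ we have $E(0)=0$, so all the $x_j$ vanish.
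\end{proof}

\paraga If $\alpha\in D$ and $\lambda(c,\alpha)=0$, then~\eqref{HJ} says that the graph of $v$ is a KAM torus with frequency $\alpha$ and energy $e$. We now parametrize these tori so that their frequency is a gradient.

\begin{proposition}\label{effective}
There exist a ball $B\subset\R^n$ centered at $0$, a smooth function $h:B\to\R$ with $h(0)=0$ and $\nabla h(0)=\omega$, and a smooth embedding $\Gamma:\T^n\times B\to\T^n\times\R^n$ of the form $\Gamma(\theta,y)=(\theta,y+O(|y|^2))$, with the following property. Whenever $\nabla h(y)\in D$, the set $\Gamma(\T^n\times\{y\})$ is a KAM torus with frequency $\nabla h(y)$, on which $H=h(y)$.
\end{proposition}

\begin{proof}
We keep the notation $Mf=\int_{\T^n}f\det Dg$, and define, for all $p=(c,\alpha)$ near $(0,\omega)$,
\[ b(p)=Mv,\qquad F(p)=M\big(H(\cdot,v)\big)-\alpha\cdot c. \]
At $c=0$ we have $v=0$ and $g=\Id$. Since $\int_{\T^n}v=c$, the form~\eqref{Ham} of $H$ gives
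\begin{equation}\label{F0}
F(0,\alpha)=0,\qquad \partial_cF(0,\alpha)=\omega-\alpha,\qquad \partial_cb(0,\alpha)=\Id.
\end{equation}
Take a smooth path $p(t)$, $t\geq0$, along which $\alpha\in D$. Differentiating the first equation in~\eqref{HJ}, we get
\begin{equation}\label{dHJ}
V\cdot(\dot c+\nabla\dot S)+\dot\lambda\cdot v=\dot e.
\end{equation}
The second equation in~\eqref{HJ} implies that $M(V\cdot\nabla f)=0$ for every $f$. As $V+Dw\,V=\alpha$, it also implies that $MV=\alpha$. Applying $M$ to~\eqref{dHJ} thus gives $\dot e=\alpha\cdot\dot c+\dot\lambda\cdot b$. Along the path $F=e-\lambda\cdot b-\alpha\cdot c$, and therefore
\[ \dot F=-\lambda\cdot\dot b-c\cdot\dot\alpha. \]
We may vary $c$ freely, and we may replace $\alpha$ by $(1+t)\alpha$ without leaving $D$. Since $\partial_cb$ is invertible near $(0,\omega)$, we conclude that
\begin{equation}\label{crit}
\alpha\in D,\quad \partial_cF=0\qquad\Longrightarrow\qquad \lambda=0,\quad F-\alpha\cdot\partial_\alpha F=F+\alpha\cdot c=e.
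\end{equation}

By~\eqref{F0}, the equation $\partial_cF(c,\alpha)=0$ has a smooth local solution $\alpha=\Omega(c)$ with $\Omega(0)=\omega$. Set $y(c)=-\partial_\alpha F(c,\Omega(c))$. By~\eqref{F0} again, $y(0)=0$ and $Dy(0)=\Id$, so $y$ is a local coordinate. Define
\[ h(y(c))=F(c,\Omega(c))+\Omega(c)\cdot y(c),\qquad \Gamma(\theta,y(c))=\big(\theta,v(\theta,c,\Omega(c))\big). \]
Then $dh=\Omega\cdot dy$, that is $\nabla h=\Omega$, and the assertion about KAM tori follows from~\eqref{crit}.

It remains to check the form of $\Gamma$. Varying $c$ at $p=(0,\omega)$, equation~\eqref{dHJ} says that $\omega\cdot\nabla\dot S$ is constant. As $\omega$ is non-resonant, $\nabla\dot S=0$. So $\partial_cv=\Id$ at this point, while $\partial_\alpha v=0$. Hence $\Gamma(\theta,y)=(\theta,y+O(|y|^2))$, and $\Gamma$ is an embedding if $B$ is small.
\end{proof}

\paraga The following statement is the heart of the proof. It is essential that the exponent depends only on the dimension, since $\tau$ has to be chosen before $h$ is constructed.

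\begin{proposition}\label{ruling}
Let $f$ be smooth near $0\in\R^m$, with $\nabla f(0)=0$, and let $\nu_m=66^{m-1}$. At least one of the following holds.
\begin{itemize}
\item[(a)] There is a sequence $y_j\to0$ such that $\delta_j:=|\nabla f(y_j)|>0$, the Hessian $D^2f(y_j)$ is invertible, and $|D^2f(y_j)^{-1}|\leq\delta_j^{-\nu_m}$.
\item[(b)] The gradient $\nabla f$ vanishes on a segment of positive length centered at $0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $s_1\geq\dots\geq s_m$ be the absolute values of the eigenvalues of $D^2f$, and $\nu_r=66^{r-1}$. Say that $(P_r)$ holds if $s_r(y_j)\geq|\nabla f(y_j)|^{\nu_r}>0$ along some sequence $y_j\to0$. Thus (a) is $(P_m)$. If $(P_r)$ fails, then $s_r\leq|\nabla f|^{\nu_r}$ on a whole neighborhood of $0$. Indeed, this holds on the closure of $\{\nabla f\neq0\}$ by continuity, and elsewhere $D^2f=0$.

If $(P_1)$ fails, then $|D^2f|\leq|\nabla f|$ near $0$, so $\nabla f$ vanishes near $0$ by Gronwall's lemma. It therefore suffices to prove (b) when, for some $1\leq r<m$, $(P_r)$ holds and
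\begin{equation}\label{small}
s_{r+1}(y)\leq|\nabla f(y)|^{66\nu_r},\qquad |y|\leq\rho,
\end{equation}
for some $0<\rho\leq1$. Let $y_j$ be given by $(P_r)$. Fix a large $j$ and put
\[ \delta=|\nabla f(y_j)|,\qquad \Lambda=\delta^{-3\nu_r}. \]
Constants will not depend on $j$. Choose orthonormal coordinates $y=(u,z)\in\R^r\times\R^{m-r}$ which diagonalize $D^2f(y_j)$, with $u$ corresponding to $s_1,\dots,s_r$. Let $A=f_{uu}$, so that $|A(y_j)^{-1}|\leq\Lambda^{1/3}$. Where $A$ is invertible, let
\[ \Sigma=f_{zz}-f_{zu}A^{-1}f_{uz} \]
be the Schur complement, and let $q=\Sigma_{11}$ be its first entry.

On this open set $(\xi,z)=(f_u,z)$ are local coordinates. Among the corresponding coordinate vector fields, which commute, are
\[ \partial_\xi=A^{-1}\partial_u,\qquad X=\partial_{z_1}-(A^{-1}f_{uz_1})\cdot\partial_u. \]
We have $Xf_u=0$, and $Xf_z$ is the first column of $\Sigma$. The partial Legendre transform $L=f-\xi\cdot u$ satisfies $dL=-u\cdot d\xi+f_z\cdot dz$. Hence $\partial_\xi L=-u$, $\partial_\xi^2L=-A^{-1}$ and $X^2L=q$, which gives
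\begin{equation}\label{ident}
X^2u=-\partial_\xi q,\qquad X^2(A^{-1})=-\partial_\xi^2q.
\end{equation}

Call a point $y$ \emph{good} if $|y|\leq\rho/2$, $|\nabla f(y)|\leq2\delta$, and $A(y)$ is invertible with $|A(y)^{-1}|\leq\Lambda$. Good points form a compact set, which contains $y_j$. On the ball of radius $\Lambda^{-8}$ around a good point, we have $|A^{-1}|\leq2\Lambda$ and $|\nabla f|\leq3\delta$. By~\eqref{small}, the Hessian is there within $C\Lambda^{-22}$ of a matrix of rank at most $r$. The upper left block of that matrix is invertible, with inverse bounded by $4\Lambda$, so its Schur complement is zero. It follows that on this ball
\[ |\Sigma|\leq C\Lambda^2\Lambda^{-22}=C\Lambda^{-20}. \]
Direct differentiation also gives $|D^3q|\leq C\Lambda^4$ there. The Taylor polynomial of degree two of $q$ at the center is therefore $O(\Lambda^{-20})$ on the ball. So at every good point $|Dq|\leq C\Lambda^{-12}$ and $|D^2q|\leq C\Lambda^{-4}$, whence
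\begin{equation}\label{qest}
|\partial_\xi q|\leq C\Lambda|Dq|\leq C\Lambda^{-11},\qquad |\partial_\xi^2q|\leq C(\Lambda^2|D^2q|+\Lambda^3|Dq|)\leq C\Lambda^{-2}.
\end{equation}

Let $y(t)$ be the integral curve of $X$ with $y(0)=y_j$. Its initial velocity $e_j$ is a unit vector, because $f_{uz}(y_j)=0$. Also $|X(A^{-1})|\leq C\Lambda^{2/3}$ at $y_j$. As long as $|t|\leq\rho/4$ and the curve remains good, \eqref{ident}, \eqref{qest} and the bound on $\Sigma$ give
\[ |y(t)-y_j-te_j|\leq C\Lambda^{-11},\qquad |\nabla f(y(t))|\leq\delta+C\Lambda^{-20},\qquad |A(y(t))^{-1}|\leq C\Lambda^{2/3}. \]
For large $j$, these bounds imply that the three inequalities defining good points are strict. The curve is thus defined and good for all $|t|\leq\rho/4$. Let $j\to\infty$ along a subsequence for which $e_j$ tends to a unit vector $e_\infty$. We obtain $\nabla f(te_\infty)=0$ for $|t|\leq\rho/4$.
\end{proof}

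\paraga We can now choose $\gamma$ and $\tau$. Let $\omega\in D(4\gamma,\tau_0)$, and set
\[ \nu=66^{n-1},\qquad \tau=n+(2n\nu+1)(\tau_0+1). \]
Let $\delta$ be small. If $|\alpha-\omega|\leq2\delta$ and $|k\cdot\alpha|<2\gamma|k|^{-\tau}$, then $2\delta|k|>2\gamma|k|^{-\tau_0}$, that is $|k|>(\gamma/\delta)^{1/(\tau_0+1)}$. Each such $k$ excludes a set of vectors $\alpha$ of measure at most $C|k|^{-\tau}$. Summing over $k$,
\begin{equation}\label{density}
\mathrm{Leb}\{\alpha\notin D(2\gamma,\tau) \;|\; |\alpha-\omega|\leq2\delta\}\leq C\delta^{2n\nu+1}.
\end{equation}
The same estimate holds for the Lebesgue measure of the hyperplane $\{\alpha_n=\omega_n\}$, because the vectors $k=(0,\dots,0,k_n)$ exclude nothing there.

Let $h$ and $\Gamma$ be given by Proposition~\ref{effective}, and apply Proposition~\ref{ruling} to $f(y)=h(y)-\omega\cdot y$. In case (b), $\nabla h=\omega$ on a segment centered at $0$, which gives a smooth one-parameter family of KAM tori. In case (a), we use the inverse function theorem and the boundedness of $D^3f$. They show that $\nabla h$ is a diffeomorphism from a ball of radius comparable to $\delta_j^\nu$ around $y_j$ onto a set containing the ball of radius $\delta_j^{2\nu}/C$ around $\nabla h(y_j)$. The latter ball lies within $2\delta_j$ of $\omega$, and has measure at least $\delta_j^{2n\nu}/C$. By~\eqref{density}, it meets $D(2\gamma,\tau)$ in a set of positive measure when $j$ is large. So $\{\nabla h\in D\}$ has positive measure in every neighborhood of $0$. Applying $\Gamma$, we get a positive measure of KAM tori in every neighborhood of $\Tw$.

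The argument can also be carried out at energy zero. Write $y=(y',y_n)$. As $\omega_n\neq0$, the set $\{h=0\}$ is locally a graph $y_n=-\psi(y')$. Put $f(y')=\omega_n\psi(y')-\omega'\cdot y'$. Then $\nabla f(0)=0$, and on the graph
\[ \nabla h=\frac{\partial_{y_n}h}{\omega_n}\,\big(\omega+(\nabla f,0)\big). \]
The scalar factor exceeds $1/2$ near $0$. Hence every small $y'$ with $\omega+(\nabla f(y'),0)\in D(2\gamma,\tau)$ gives a KAM torus contained in $\{H=0\}$. By Proposition~\ref{ruling} in dimension $n-1$ and the hyperplane version of~\eqref{density}, the set of these $y'$ either contains a segment centered at $0$, or has positive measure in every neighborhood of $0$. Finally, $(\theta,I')$ are coordinates on $\{H=0\}$ near $\Tw$. In these coordinates the tori are the images of the sets $\T^n\times\{y'\}$ under a diffeomorphism $(\theta,y')\mapsto(\theta,y'+O(|y'|^2))$. We arrive at the following result, which contains Theorem~\ref{main}(1).

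\begin{theorem}\label{thmdio}
Let $H$ be smooth and as in~\eqref{Ham}, with $\omega$ Diophantine. At least one of the following holds.
\begin{itemize}
\item[(a)] Every neighborhood of $\Tw$ contains a union of KAM tori of positive Lebesgue measure.
\item[(b)] The torus $\Tw$ is a leaf of a smooth foliation of an $(n+1)$-dimensional submanifold by KAM tori with frequency $\omega$.
\end{itemize}
The same alternative holds inside the hypersurface $\{H=0\}$, with its $(2n-1)$-dimensional measure in (a), and with frequencies proportional to $\omega$ in (b).
\end{theorem}

The last assertion gives the case of maps. Let $\phi$ be a smooth symplectic embedding of a neighborhood of $\T^m\times\{0\}$ into $\T^m\times\R^m$, such that $\phi(\theta,0)=(\theta+\beta,0)$ with $(1,\beta)$ Diophantine. Then $\phi(\theta,I)=(\theta+\beta+O(|I|),I+O(|I|^2))$. Conjugating $\phi$ by the dilations $I\mapsto tI$ yields a smooth symplectic isotopy $\phi_t$ from the translation $\phi_0$ to $\phi_1=\phi$. The isotopy $\phi_0^{-1}\phi_t$ fixes the zero section pointwise, so it is generated by a Hamiltonian $K_t=O(|I|^2)$. After a change of time, $K_t$ vanishes near $t=0$ and $t=1$. Then
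\[ H=I_0+\beta\cdot I+K_{\theta_0}(\theta-\theta_0\beta,I),\qquad \theta_0\in[0,1], \]
is of the form~\eqref{Ham}, and $\phi$ is its return map to $\{\theta_0=0\}$ in $\{H=0\}$. On the tori obtained above, $\dot\theta_0=1$ forces the first frequency to be $1$ and the first component of $w$ to be constant. Their sections are therefore Lagrangian graphs on which $\phi$ is smoothly conjugate to a Diophantine translation. They accumulate on $\T^m\times\{0\}$, with positive measure or in a smooth one-parameter family. For $m=1$ both cases give positive measure, as in Herman's theorem.

\paraga Before turning to Liouville frequencies, we show that Theorem~\ref{thmdio} is optimal for $n\geq3$.

\begin{theorem}\label{thmline}
Let $n\geq3$, let $\omega$ be non-resonant, and let $\ell$ be a line through $0$ orthogonal to $\omega$. There exist an open neighborhood $\mathcal U$ of $\Tw$ and a smooth $H$ on $\mathcal U$ such that $H-\omega\cdot I$ is flat along $\T^n\times\ell$, and every orbit starting outside $\T^n\times\ell$ leaves $\mathcal U$ both in the future and in the past.
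\end{theorem}

\begin{proof}
Choose orthonormal vectors $u,u'$ orthogonal to $\omega$, with $\ell=\R u$, and let $\pi$ be the orthogonal projection onto $u^\perp$. Put $\varepsilon_j=2^{-j^2}$, and choose $k_j\in\Z^n$ such that
\[ u_j:=\varepsilon_j^2k_j=u+\varepsilon_ju'+O(\varepsilon_j^2). \]
The plane spanned by $k_j$ and $k_{j+1}$ contains $u_j=u+O(\varepsilon_j)$ and $(u_j-u_{j+1})/(\varepsilon_j-\varepsilon_{j+1})=u'+O(\varepsilon_j)$. The projection $\omega_j$ of $\omega$ onto its orthogonal complement therefore satisfies
\[ \omega_j=\omega+O(\varepsilon_j),\qquad k_j\cdot\omega_{j-1}=k_j\cdot\omega_j=0. \]

\emph{A resonant integrable Hamiltonian.} Let $\sigma(I)=-\log_2|\pi I|$ and $\sigma_j(I)=-\log_2\dist(I,\R k_j)$. For $j\geq j_0$, with $j_0$ large, consider the shell
\[ \mathcal S_j=\{|u\cdot I|<100,\ |\sigma(I)-j|<4/5\}, \]
on which $\sigma_j=\sigma+O(2^j\varepsilon_j)$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1/10]$ and to $1$ on $[1/10,\infty)$. On $\mathcal S_j$, set
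\[ h(I)=\omega_{j-1}\cdot I+\chi(\sigma_j(I)-j)\,(\omega_j-\omega_{j-1})\cdot I. \]
On $\mathcal S_j\cap\mathcal S_{j+1}$ both definitions give $\omega_j\cdot I$. On $\mathcal S_j$ we have $k_j\cdot\nabla h=0$, and the derivatives of order $l$ of $h-\omega\cdot I$ are $O(2^{jl}\varepsilon_{j-1})$. So $h-\omega\cdot I$ extends smoothly to $\ell$ and is flat there.

\emph{A foliation by stretched graphs.} Let $\rho\geq0$ be smooth and supported in $[-3/5,3/5]$, with $\sum_{j\in\Z}\rho(\cdot-j)=1$. Let $s:\T\to[0,10]$ be smooth and supported in an arc of length $1/20$, with $s(0)=10$. For $c\notin\ell$, the equation
\begin{equation}\label{graph}
I=c+\sum_{j\geq j_0}\rho(\sigma(c)-j)\,s(k_j\cdot\theta)\,u_j
\end{equation}
defines a Lagrangian graph. Call $j$ \emph{active} if $\rho(\sigma(c)-j)\neq0$. At most two indices are active.

For fixed $\theta$, the induced map $\pi c\mapsto\pi I$ differs from the identity by $O(2^j\varepsilon_{j-1})$ in the $C^1$ norm on the $j$-th shell, and $u\cdot(I-c)$ depends only on $\pi c$. So~\eqref{graph} has a unique smooth solution $c=c(\theta,I)$ for $I\notin\ell$, and $c(\theta,I+tu)=c(\theta,I)+tu$. For $I\in\mathcal S_j$ we have $\sigma(c)=\sigma(I)+o(1)$ and $\partial_Ic=O(2^j)$, and the derivatives of $c$ of order $l$ are $O(2^{C_lj^2})$. The components of $c$ Poisson commute, since the fibers of $c$ are Lagrangian.

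On $\mathcal U=\T^n\times\{|u\cdot I|<1,\ |\pi I|<2^{-j_0-2}\}$, define
\[ H=h(I)+\eta(\theta,I),\qquad \eta=(u\cdot c)\,\beta,\qquad \beta=\exp(-1/|\pi c|). \]
On $\mathcal S_j$ we have $\beta\leq\exp(-2^{j-1})$, so $\eta$ extends smoothly to $\T^n\times\ell$ and is flat there. By~\eqref{graph}, one goes from $c$ to $I$ along at most two segments parallel to the active vectors $k_j$, and this path stays in $\mathcal S_j$ for each active $j$. Hence $h(I)=h(c)$. Outside $\T^n\times\ell$, the Hamiltonian is thus a function of $c$, and $c$ is conserved.

\emph{Escape.} Suppose that a half-orbit outside $\T^n\times\ell$ stays in $\mathcal U$. For each active $j$,
\[ u_j\cdot\dot\theta=u_j\cdot\partial_I\eta=\beta+(u_j-u)\cdot\partial_I\eta=\beta\,(1+O(8^j\varepsilon_j))\in[\beta/2,2\beta]. \]
So $k_j\cdot\theta$ winds monotonically around $\T$, and spends at most one fifth of the duration of each turn in the support of $s$. There is consequently a time at which all the terms of the sum in~\eqref{graph} vanish, and then $u\cdot I=u\cdot c$. On the other hand, some active $j$ has $\rho(\sigma(c)-j)\geq1/2$, and when $k_j\cdot\theta=0$ we get $u\cdot I\geq u\cdot c+4$. This contradicts $|u\cdot I|<1$.
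\end{proof}

\paraga We come to the Liouville case. Write $T_c=\T^n\times\{c\}$. A map will be called \emph{entire} if it extends holomorphically to $(\C/\Z)^n\times\C^n$. The conjugacies are provided by the following statement.

\begin{proposition}\label{stretch}
Let $0<r<R$, $k\in\Z^n\setminus\{0\}$ and $\hat k=k/|k|$. There is a symplectic diffeomorphism $\varphi$ of $\T^n\times\R^n$ such that
\begin{itemize}
\item[(i)] $I\circ\varphi^{-1}=I+Y\hat k$ for some scalar function $Y$;
\item[(ii)] none of the tori $\varphi(T_c)$, $c\in\R^n$, is contained in $\{3r<|I|<R\}$.
\end{itemize}
One can require in addition either one of the following properties.
\begin{itemize}
\item[(S)] The map $\varphi$ is the identity on $\{|I|\leq r/2\}$, and for each $l$ the $C^l$ norm of $Y$ is at most $C|k|^C$, where $C$ depends only on $n,l,r,R$.
\item[(A)] The maps $\varphi^{\pm1}$ are entire, and $\varphi(\theta,0)$ is as close as we wish to $(\theta,0)$, uniformly for $|\mathrm{Im}\,\theta|\leq1$.
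\end{itemize}
\end{proposition}

\begin{proof}
Given $\eta>0$ and a function $a(I)$, consider the symplectic shears
\[ U(\theta,I)=(\theta,I+\eta\cos(2\pi k\cdot\theta)\hat k),\qquad W(\theta,I)=(\theta+\nabla a(I),I), \]
and set
\[ \varphi=(W^{-1}\circ U^{-1}\circ W\circ U)^q,\qquad q=\lceil R/\eta\rceil. \]
Property (i) is clear. For any $c$, both shears preserve $\T^n\times(c+\R k)$. Through the map $(\theta,c+y\hat k)\mapsto(x,y)=(k\cdot\theta,y)$, they induce exact symplectic shears of the cylinder $\T\times\R$. The map induced by $\varphi$ sends $\{y=0\}$ to an embedded essential loop along which $\int y\,dx=0$. By Stokes' formula, this loop meets $\{y=0\}$. Hence $\varphi(T_c)$ meets $T_c$, which proves (ii) for $|c|\leq3r$.

Suppose now that
\begin{equation}\label{half}
\nabla a(I)=\frac{k}{2|k|^2}\qquad\text{for real } |I|\geq2r.
\end{equation}
In this region $W$ changes the sign of $\cos(2\pi k\cdot\theta)$. Let $|c|>3r$. Choose a sign such that $\pm k\cdot c\geq0$, and then $\theta$ such that $\cos(2\pi k\cdot\theta)=\pm1$. Starting from $(\theta,c)$, each occurrence of $U$ or $U^{-1}$ in $\varphi$ adds $\pm\eta\hat k$ to the action, which therefore remains in $\{|I|>3r\}$. Thus
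\begin{equation}\label{push}
\varphi(\theta,c)=(\theta,c\pm2q\eta\hat k),\qquad |c\pm2q\eta\hat k|\geq2R,
\end{equation}
and (ii) follows.

To obtain (S), take $\eta=r/4$ and $a(I)=\chi(|I|/r)\,k\cdot I/(2|k|^2)$, where $\chi$ is smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then~\eqref{half} holds. As $W$ is the identity on $\{|I|\leq r\}$, the map $\varphi$ is the identity on $\{|I|\leq r/2\}$. The number $q$ does not depend on $k$, so the bound on $Y$ follows from the chain rule.

To obtain (A), choose $\eta$ such that $\eta|\cos(2\pi k\cdot\theta)|\leq r/4$ for $|\mathrm{Im}\,\theta|\leq2$, and take
\[ a(I)=\Big(1-\exp\big(-(r^{-2}I\cdot I)^m\big)\Big)\frac{k\cdot I}{2|k|^2}. \]
Let the integer $m$ tend to infinity, with $\eta$ and $q$ fixed. Then $\nabla a\to k/(2|k|^2)$ uniformly on the real set $\{|I|\geq2r\}$. As $U^{\pm1}$ are Lipschitz, \eqref{push} holds up to an error which tends to zero uniformly in $c$. So (ii) holds for large $m$. On the other hand, $\nabla a\to0$ uniformly on the complex ball $\{|I|\leq r/2\}$. The commutator of $W$ and $U$ therefore tends to the identity uniformly on the complex set $\{|\mathrm{Im}\,\theta|\leq3/2,\ |I|\leq r/8\}$, and its $q$-th power does so on $\{|\mathrm{Im}\,\theta|\leq1,\ I=0\}$.
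\end{proof}

\paraga We now construct inductively, starting from $\Phi_0=\Id$,
\[ \Phi_j=\Phi_{j-1}\circ\varphi_j,\qquad H_j=\omega\cdot(I\circ\Phi_j^{-1}),\qquad \mathcal T_j=\Phi_j(T_0). \]
In the smooth case, $|\,.\,|_j$ denotes the $C^j$ norm on $\{|I|\leq j\}$. In the analytic case, it denotes the $C^1$ norm on the complex domain $\{|\mathrm{Im}\,\theta|\leq j,\ |I|\leq j\}$.

Given $\Phi_{j-1}$, consider the compact set
\[ A_j=\{z=(\theta,I)\in\T^n\times\R^n \;|\; |I|\leq j,\ \dist(z,\mathcal T_{j-1})\geq1/j\}. \]
Choose $r$ and $R$ such that $\Phi_{j-1}^{-1}(A_j)\subset\{3r<|I|<R\}$. For a vector $k_j$ to be chosen, let $\varphi_j$ and $Y_j$ be given by Proposition~\ref{stretch}. By (i),
\begin{equation}\label{diff}
H_j-H_{j-1}=(\omega\cdot\hat k_j)\,Y_j\circ\Phi_{j-1}^{-1}.
\end{equation}
Every orbit of $H_j$ is dense in one of the tori $\Phi_j(T_c)$. By (ii), no complete orbit of $H_j$ is contained in $A_j$. By Ascoli's theorem, there is $\epsilon_j>0$ such that the same is true for every smooth Hamiltonian whose differential is within $\epsilon_j$ of $dH_j$ on $A_j$.

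Suppose that at each step $k_j$ can be chosen so that
\begin{equation}\label{conv}
|H_j-H_{j-1}|_j\leq2^{-j}\min(1,\epsilon_1,\dots,\epsilon_{j-1}),
\end{equation}
and that $\mathcal T_j$ converges to a torus $\mathcal T$ in the Hausdorff distance. Then $H_j$ converges to a Hamiltonian $H$, smooth or entire according to the case, which has no complete orbit in any $A_j$. A compact set disjoint from $\mathcal T$ is contained in $A_j$ for large $j$. Hence
\begin{equation}\label{meets}
\text{every non-empty compact invariant set of $H$ meets $\mathcal T$.}
\end{equation}

In the smooth case we use (S). Since $\Phi_{j-1}$, $r$ and $R$ do not depend on $k_j$, formula~\eqref{diff} gives $|H_j-H_{j-1}|_j\leq C_j|k_j|^{C_j}|\omega\cdot k_j|$, with $C_j$ independent of $k_j$. If $\omega$ is Liouville, we can therefore achieve~\eqref{conv}. Each $\Phi_j$ is the identity near $\Tw$. So $\mathcal T=\Tw$, and $H-\omega\cdot I$ is flat along $\Tw$. As the flow on $\Tw$ is minimal, a compact invariant set which meets $\Tw$ contains it. This gives Theorem~\ref{main}(2), in the following form.

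\begin{theorem}\label{thmsmooth}
Let $n\geq2$ and let $\omega$ be Liouville. There is a smooth $H$ on $\T^n\times\R^n$ such that $H-\omega\cdot I$ is flat along $\Tw$, and every non-empty compact invariant set contains $\Tw$.
\end{theorem}

\paraga In the analytic case we use (A), and the torus is allowed to move. Fix a small $\epsilon_0>0$. Once $k_j$ is given, we choose $\varphi_j$ such that
\begin{equation}\label{emb}
\sup_{|\mathrm{Im}\,\theta|\leq1}|\Phi_j(\theta,0)-\Phi_{j-1}(\theta,0)|\leq2^{-j}\epsilon_0.
\end{equation}
None of the choices of $r$, $R$ and $\varphi_j$ involves $\omega$. We make them once and for all, for every finite sequence $(k_1,\dots,k_j)$ of non-zero integer vectors. The entire function $Y_j\circ\Phi_{j-1}^{-1}$ then depends only on this sequence, and we can define
\[ \Theta(N)=1+\max\big\{|Y_j\circ\Phi_{j-1}^{-1}|_j \;\big|\; j\leq N,\ |k_1|,\dots,|k_j|\leq N\big\},\qquad N\geq1. \]
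Assume that $\omega$ is non-resonant and that
\begin{equation}\label{arith}
\liminf_{|k|\to\infty}\ \Theta(|k|)\,|k\cdot\omega|=0.
\end{equation}
By~\eqref{diff}, we can then achieve~\eqref{conv} at each step, and the limit $H$ is entire.

By~\eqref{emb}, the embeddings $\Phi_j(\cdot,0)$ converge on the strip $\{|\mathrm{Im}\,\theta|<1\}$ to a holomorphic map $K=(g,v)$. If $\epsilon_0$ is small, Cauchy's estimates show that $g$ is a real-analytic diffeomorphism of $\T^n$. Passing to the limit, $\mathcal T=K(\T^n)$ is Lagrangian, $H\circ K=0$, and the Hamiltonian vector field of $H$ at $K(\theta)$ is $DK(\theta)\omega$. The map
\[ \Xi(\theta,I)=\big(g(\theta),\,v(\theta)+{}^tDg(\theta)^{-1}I\big) \]
is a cotangent lift followed by the translation by a closed one-form. It is thus a real-analytic symplectic diffeomorphism of $\T^n\times\R^n$. It sends $\Tw$ to $\mathcal T$, and $H\circ\Xi$ has the form~\eqref{Ham}. By~\eqref{meets} and minimality, every non-empty compact invariant set of $H\circ\Xi$ contains $\Tw$.

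Finally, for each $N$, consider the set of vectors $\omega$ such that $\Theta(|k|)|k\cdot\omega|<1/N$ for some $|k|\geq N$. It is open, and it contains $\Q^n$ because $n\geq2$. Non-resonant vectors form a dense $G_\delta$ set, so Baire's theorem completes the proof of the following statement, and of Theorem~\ref{main}.

\begin{theorem}\label{thmana}
For each $n\geq2$ there is a function $\Theta:[1,\infty)\to[1,\infty)$ with the following property. For every non-resonant $\omega$ satisfying~\eqref{arith}, there is a real-analytic $H$ on $\T^n\times\R^n$, of the form~\eqref{Ham}, such that every non-empty compact invariant set contains $\Tw$. These frequencies form a dense $G_\delta$ subset of $\R^n$.
\end{theorem}

In Theorems~\ref{thmsmooth} and~\ref{thmana} the torus is Lyapunov unstable, and in fact the forward orbit $O$ of any open neighborhood of $\Tw$ is unbounded. Suppose that $O$ were bounded. By preservation of volume, its image under the flow at any positive time would be dense in $O$, so $\overline O$ would be invariant. The boundary of $\overline O$ would then be a non-empty compact invariant set disjoint from $\Tw$, which is impossible.

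\end{document}
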